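\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ein}{\mathrm{Ein}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
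\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tS}{\widetilde{\Sigma}}
\newcommand{\eqdef}{\stackrel{\mathrm{def.}}{=}}

\begin{document}

\title{The topology and duality monodromy of non-singular U-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 MSC. Primary: 53C80, 83C75. Secondary: 53C21, 83E50.}
\keywords{U-folds, electromagnetic duality, Siegel bundles, singularity
theorems, scalar curvature}

\begin{abstract}
We study which duality structures can be carried by non-singular solutions of
four-dimensional gravity coupled to scalars and to abelian gauge fields on a
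Siegel bundle. We prove that the duality monodromy group of a static, globally
hyperbolic and geodesically complete solution is finite or infinite cyclic. No
hypothesis is made on the asymptotics, the scalar manifold or the couplings. The
same holds for stationary solutions and for generic time-dependent solutions
which admit a complete maximal Cauchy hypersurface. Conversely, after adding one
gauge field, every infinite cyclic subgroup of a modified Siegel modular group is
the monodromy of an explicit static solution of a suitable theory. The
obstruction follows from a topological singularity theorem which does not require
asymptotic flatness. Its main ingredient is that a complete oriented open
three-manifold with non-negative scalar curvature and vanishing second homology
is exhausted by domains bounded by spheres or tori. We prove this without
assuming bounded geometry. In particular, such a manifold is diffeomorphic to
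$\R^3$ if it is contractible, and it is never an open handlebody of genus at
least two.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The equations of four-dimensional ungauged supergravity are covariant under
electromagnetic duality, so their local solutions can be glued by duality
transformations. The global solutions obtained in this way are called
\emph{U-folds} \cite{Hull,gesm}. Lazaroiu and Shahbazi showed in \cite{LS} that,
once the Dirac-Schwinger-Zwanziger (DSZ) condition is imposed, the gauge fields
of a U-fold form a polarized self-dual connection on a \emph{Siegel bundle}. They
coupled this description to gravity and scalars in \cite{LSsugra}. A Siegel
bundle on a space-time $M$ is classified by a monodromy morphism
$\pi_1(M)\to\Sp_\frt(2n,\Z)$ and a twisted Chern class. The theory differs from
ordinary abelian gauge theory exactly when the monodromy is non-trivial.

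This formulation allows any monodromy and leaves open which ones are carried by
\emph{non-singular solutions}. The best known examples, the stringy cosmic
strings of \cite{GSVY}, have large monodromy groups, but their scalars diverge at
the cores of the strings. Topological conditions for a smooth U-fold to be
non-trivial were given in \cite{LSU}. General relativity gives stronger
restrictions when the behavior at infinity is prescribed. The theorems of Gannon
and Lee \cite{Gannon,Lee} and topological censorship \cite{FSW,EGP} exclude
non-singular asymptotically flat U-folds, while \cite{GalLing} treats spatially
closed expanding universes. A space-time with a duality twist need not belong to
either class. Without asymptotic conditions, the results known to us concern
special cases, notably stationary vacuum solutions \cite{Anderson} and
ultrastatic space-times, for which the question reduces to the classification of
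three-manifolds with non-negative Ricci curvature \cite{SY82,Liu}.

In this paper we answer the question with no asymptotic condition. Consider a
globally hyperbolic and null geodesically complete space-time which obeys the
dominant energy condition and has a complete maximal Cauchy hypersurface
$\Sigma$. Assume that it is either stationary or generic in the sense of
Definition \ref{def:generic}. Theorem \ref{thm:topology} shows that
\emph{$\Sigma$ is flat, or is covered by $\rS^3$ or $\R\times\rS^2$, or is a
quotient of $\R^3$ by a group isomorphic to a subgroup of $\Q$.} For solutions of
Einstein-scalar-Maxwell theories, Theorem \ref{thm:monodromy} deduces that
\emph{the duality monodromy group is finite or infinite cyclic.} Thus a U-fold of
this class whose monodromy has finite index in $\Sp(2n,\Z)$, or merely contains
$\Z^2$, is singular. The restriction is sharp. Theorem \ref{thm:existence}
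realizes every infinite cyclic group, after adding one gauge field, on the
complete static space-time:
\begin{equation*}
g=-(1+r^2)\,\dd t^2+\sqrt{1+r^2}\,(\dd z^2+\dd r^2)+\frac{r^2}{1+r^2}\,\dd\vartheta^2\, ,
\end{equation*}
where $z$ is periodic. One such solution, with monodromy of infinite order, lies
in an $N=1$ supergravity whose scalar manifold is the complex hyperbolic plane.

The proof has two parts. The first excludes wormholes, that is, essential
spheres. For stationary space-times we use the null splitting theorem of Galloway
\cite{Galloway}. For generic ones we construct marginally trapped surfaces
\cite{AM,Eichmair} between artificial barriers, and show that no component can
reach both barriers. The second part must exclude aspherical slices with free
fundamental group, such as open handlebodies. Whether these can have complete
metrics of non-negative scalar curvature is a question raised by Gromov
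\cite{Gromov}. Chodosh, Lai and Xu \cite{CLX} answered it for metrics of bounded
geometry using inverse mean curvature flow. Under the same assumption, and
building on work of Wang \cite{Wang}, they showed that a contractible such
manifold is $\R^3$. The strategy of bounding the genus of an exhaustion through a
monotone quantity is theirs. Theorem \ref{thm:exhaustion} removes the assumption
of bounded geometry, and we are not aware of an earlier proof in this generality.

To do so we use the level sets of a solution of $\Delta u=\eta|\nabla u|$, where
$\eta$ becomes large near a distant boundary. The level set method comes from
\cite{Stern,MW,AMO}. The equation, and its use with potentials like those of
Gromov's $\mu$-bubbles, come from \cite{HKK,HKKZ}. Our additional observation is
that the flux of $\eta\nabla u$ is monotone. It controls all errors caused by
$\eta$ in terms of the values of $\eta$ on a fixed compact surface, so no
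information about the geometry at infinity is needed.

The paper is organized as follows. Section \ref{sec:ufolds} defines the theories
and space-times under consideration. Section \ref{sec:scalar}, which is purely
Riemannian, treats three-manifolds with non-negative scalar curvature. Section
\ref{sec:topology} proves the topological singularity theorem. Section
\ref{sec:monodromy} applies it to Siegel bundles and constructs the examples,
whose equations of motion are verified in Appendix \ref{app:eom}.

\subsection*{Notations and conventions}

Space-times are smooth, connected, oriented and time-oriented, with signature
$(3,1)$. Three-manifolds are connected and oriented. A tilde denotes the
universal cover. A \emph{domain} in a three-manifold is a compact connected
submanifold of codimension zero whose boundary is smooth, non-empty and
\emph{connected}. We write $\Ein$ for the Einstein tensor, $R_h$ for the scalar
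curvature of a metric $h$ and $\kappa$ for the Gauss curvature of a surface. Our
conventions for Siegel bundles, tamings and period matrices are those of
\cite{LS}.


\section{Gravitating U-folds}
\label{sec:ufolds}

This section recalls the coupling of abelian gauge theory to gravity and scalars
\cite{gesm,LSsugra}, which we describe on the universal cover, and specifies what
we mean by a non-singular solution.

\subsection{Einstein-scalar-Maxwell theories}

Fix $n\geq1$ and a type $\frt=(t_1,\ldots,t_n)$. The modified Siegel modular
group $\Sp_\frt(2n,\Z)$ is the stabilizer in $\Sp(2n,\R)$ of the standard
symplectic lattice of type $\frt$.

\begin{definition}
A \emph{theory} of rank $n$ and type $\frt$ consists of a Riemannian manifold
$(X,\cG)$, a smooth function $V\geq0$ on $X$ and a smooth map $\cN=\cR+\ii\cI$
from $X$ to the Siegel upper half space of size $n$. Let $\cJ$ be the taming map
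which corresponds to $\cN$. The \emph{duality group} of the theory is:
\begin{equation*}
\mathbb{U}\eqdef\left\{(\sigma,T)\in\mathrm{Iso}(X,\cG)\times\Sp_\frt(2n,\Z)
\ \middle|\ V\circ\sigma=V\, ,\ \ \cJ\circ\sigma=T\cJ T^{-1}\right\}\, .
\end{equation*}
\end{definition}

\noindent The universal bosonic sector of ungauged supergravity is the case
$V=0$. Consider a morphism $\pi_1(M)\to\mathbb{U}$ with second component $\rho$,
an equivariant map $\varphi\colon\tM\to X$, and a Siegel bundle $P$ on $M$ whose
Siegel system $Z$ has monodromy $\rho$. Then $\cJ\circ\varphi$ descends to a
taming of the duality structure $(\cS,\omega,\cD)$ of $P$. A connection $\cA$ on
$P$ is polarized self-dual when its adjoint curvature lifts to $\tM$ as:
\begin{equation}
\label{eq:selfdual}
\cV_\cA=\begin{pmatrix}F\\-\cR F-\cI\ast_gF\end{pmatrix}\, ,\qquad
F\in\Omega^2(\tM,\R^n)\, .
\end{equation}

\begin{definition}
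A \emph{U-fold} is a system $(M,g,\varphi,P,\cA)$ as above such that $\cA$ is
polarized self-dual and $(g,\varphi)$ satisfies on $\tM$ the Euler-Lagrange
equations of:
\begin{equation}
\label{eq:lagrangian}
R_g-2|\dd\varphi|^2-2V-\cI_{AB}F^A_{ab}F^{B\,ab}
+\cR_{AB}F^A_{ab}(\ast_gF^B)^{ab}\, .
\end{equation}
Its \emph{monodromy group} is $\rho(\pi_1(M))\subset\Sp_\frt(2n,\Z)$.
\end{definition}

\noindent The Einstein equations read:
\begin{equation*}
\Ein_{ab}=2(\varphi^\ast\cG)_{ab}-(|\dd\varphi|^2+V)g_{ab}
+2\cI_{AB}\Big(F^A_{ac}F^{B\,c}_{\ b}-\tfrac14g_{ab}F^A_{cd}F^{B\,cd}\Big)\, .
\end{equation*}
They imply the \emph{dominant energy condition}, namely $\Ein(v,v')\geq0$ for all
future causal vectors $v,v'$. Since the scalar, potential and gauge terms satisfy
this condition separately, any null vector $\ell$ and timelike vector $e$ at a
point obey:
\begin{equation}
\label{eq:vanishing}
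\Ric(\ell,\ell)=0\ \Longrightarrow\ \dd\varphi(\ell)=0\, ,\qquad
\Ein(e,e)=0\ \Longrightarrow\ \dd\varphi=0\ \text{ and }\ \cV_\cA=0\, .
\end{equation}

\subsection{Regular space-times}

Let $\Sigma$ be a spacelike hypersurface with future unit normal $e_0$, induced
metric $h$ and second fundamental form $k$. Set $\mu\eqdef\Ein(e_0,e_0)$ and
$J\eqdef\Ein(e_0,\cdot)|_{T\Sigma}$. The dominant energy condition gives
$\mu\geq|J|$. If $\Sigma$ is maximal, that is $\mathrm{tr}_hk=0$, the Hamiltonian
constraint becomes:
\begin{equation}
\label{eq:constraint}
R_h=2\mu+|k|^2\geq0\, .
\end{equation}

\begin{definition}
A \emph{regular space-time} $(M,g,\Sigma)$ is a null geodesically complete
space-time which obeys the dominant energy condition, together with a smooth
spacelike Cauchy hypersurface $\Sigma$ which is complete and maximal.
\end{definition}

\begin{definition}
\label{def:generic}
A space-time with a smooth spacelike Cauchy hypersurface $\Sigma$ is:
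\begin{itemize}[leftmargin=*]
\item \emph{stationary}, if it has a complete timelike Killing field. For a
U-fold we also require $\varphi$ to be constant along the orbits of this field.
\item \emph{generic}, if $\mu>|J|$ on $\Sigma$ and there is no complete null
geodesic ray $c$ issuing from $\Sigma$ along which the tidal operator
$v\mapsto\mathrm{Riem}(v,\dot c)\dot c$ of $\dot c^\perp/\R\dot c$ vanishes
identically.
\end{itemize}
\end{definition}

\begin{remark}
\label{rem:static}
The trace of the tidal operator is $\Ric(\dot c,\dot c)$, so a space-time is
generic whenever the dominant energy condition is strict at the points of
$\Sigma$. A static space-time $(\R\times\Sigma,-N^2\dd t^2+h)$ which obeys the
dominant energy condition is regular as soon as it is globally hyperbolic and
geodesically complete. Indeed, its slices are then Cauchy hypersurfaces
\cite{Sanchez}, and they are closed and totally geodesic.
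\end{remark}


\section{Open three-manifolds with non-negative scalar curvature}
\label{sec:scalar}

In this section we bound the genus at infinity of a complete three-manifold
$(\Sigma,h)$ with $R_h\geq0$. We first work on a compact connected region
$D=\Omega\setminus\mathrm{int}\,K$, where $K\subset\mathrm{int}\,\Omega$ are two
domains.

\subsection{Damped potentials}

\begin{definition}
A \emph{damping function} on $D$ is a smooth function $\eta>0$ such that
$|\nabla\eta|\leq\eta^2/2$. A \emph{damped potential} is a solution of:
\begin{equation}
\label{eq:damped}
\Delta u=\eta|\nabla u|\, ,\qquad u|_{\partial K}=1\, ,\qquad
u|_{\partial\Omega}=0\, .
\end{equation}
\end{definition}

\noindent The following is standard, compare \cite{HKK}.

\begin{lemma}
\label{lemma:existence}
For every damping function there is a damped potential $u$ which lies in
$W^{3,p}(D)$ for all $p<\infty$. It is smooth where $\nabla u\neq0$ and satisfies
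$0<u<1$ in the interior of $D$. The values $0$, $1$ and almost all $s\in(0,1)$
are regular.
\end{lemma}

\begin{proof}
For $\lambda\in[0,1]$, a solution of $\Delta u=\lambda\eta|\nabla u|$ with these
boundary values solves a linear equation:
\begin{equation}
\label{eq:linear}
\Delta u=\langle Y_0,\nabla u\rangle\, ,\qquad|Y_0|\leq\eta\, .
\end{equation}
Hence $0\leq u\leq1$, and the linear $W^{2,p}$ estimate bounds $u$ in
$C^{1,\alpha}$ independently of $\lambda$. The Leray-Schauder theorem gives a
solution for $\lambda=1$. Since $|\nabla u|\in W^{1,p}$, we have $u\in W^{3,p}$,
and $u$ is smooth off its critical set by elliptic regularity. The strong maximum
principle and the Hopf lemma apply to \eqref{eq:linear}. Finally, Sard's theorem
holds in dimension three for functions of class $W^{3,p}$ with $p>3$
\cite{Figalli}.
\end{proof}

\subsection{The fluxes of a damped potential}

Set $w\eqdef|\nabla u|$. Where $w>0$, let $\nu\eqdef\nabla u/w$, let $A$ be the
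second fundamental form of the level sets $S_s\eqdef u^{-1}(s)$ with respect to
$-\nu$, and let $H=\mathrm{tr}A=-\dv\nu$. Equation \eqref{eq:damped} gives:
\begin{equation}
\label{eq:nuw}
\nu(w)=(H+\eta)w\, .
\end{equation}
Put $\Theta\eqdef H+\frac23\eta$. For each regular value $s$, define:
\begin{equation*}
I(s)\eqdef\int_{S_s}\eta w\, ,\qquad W(s)\eqdef\int_{S_s}w^2\, ,\qquad
B(s)\eqdef\int_{S_s}\Theta w\, .
\end{equation*}

\begin{prop}
\label{prop:fluxes}
Suppose that $R_h\geq0$ on $D$. For all regular values $a<b$, we have:
\begin{align}
I(a)&\leq I(b)\, ,\label{eq:I}\\
W(b)-W(a)&=\int_a^b\Big(B+\frac43I\Big)\dd s\, ,\label{eq:W}\\
B(b)-B(a)&\geq\int_a^b\Big(\frac{3B^2}{4W}-2\pi\chi(S_s)\Big)\dd s\, .\label{eq:B}
\end{align}
\end{prop}

\begin{proof}
The quantities $I$ and $W$ are the fluxes in the direction $\nu$ of the Lipschitz
vector fields $\eta\nabla u$ and $w\nabla u$. Their divergences vanish almost
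everywhere on $\{w=0\}$, while on $\{w>0\}$ we have:
\begin{equation*}
\dv(\eta\nabla u)=\big(\nu(\eta)+\eta^2\big)w\geq0\, ,\qquad
\dv(w\nabla u)=(H+2\eta)w^2=\Big(\Theta+\frac43\eta\Big)w^2\, .
\end{equation*}
The divergence theorem and the coarea formula give \eqref{eq:I} and \eqref{eq:W}.

By \eqref{eq:nuw}, $B$ is the flux of $Y\eqdef\nabla w-\frac13\eta\nabla u$. On
$\{w>0\}$, the Bochner formula and the Gauss equation give:
\begin{equation*}
\frac{\Delta w}{w}=\frac{|\nabla^2u|^2-|\nabla w|^2}{w^2}+\Ric_h(\nu,\nu)
+\frac{\nu(\eta w)}{w}\, ,\qquad
2\Ric_h(\nu,\nu)=R_h-2\kappa+H^2-|A|^2\, .
\end{equation*}
The vector $\nabla w$ is the row $\nabla^2u(\nu,\cdot)$ of the Hessian, whose
tangential block is $-wA$. Thus $|\nabla^2u|^2-|\nabla w|^2\geq w^2|A|^2$. Using
$|A|^2\geq H^2/2$, equation \eqref{eq:nuw} and $\nu(\eta)\geq-\eta^2/2$, we find:
\begin{equation}
\label{eq:divY}
\frac{\dv Y}{w}\geq-\kappa+\frac34H^2+\eta H+\frac23\big(\eta^2+\nu(\eta)\big)
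\geq-\kappa+\frac34\Theta^2\, .
\end{equation}

To integrate across the critical set, let $w_\delta\eqdef\sqrt{w^2+\delta}$. This
function lies in $W^{2,p}$ and satisfies almost everywhere:
\begin{equation*}
w_\delta\Delta w_\delta=|\nabla^2u|^2-|\nabla w_\delta|^2
+\Ric_h(\nabla u,\nabla u)+\langle\nabla u,\nabla\Delta u\rangle\, .
\end{equation*}
Since $|\nabla w_\delta|\leq|\nabla^2u|$ and $\Delta u$ is Lipschitz,
$\Delta w_\delta$ is bounded below independently of $\delta$. It is non-negative
almost everywhere on $\{w=0\}$ and tends to $\Delta w$ on $\{w>0\}$ as
$\delta\to0$. Moreover, $\nabla w_\delta\to\nabla w$ uniformly on $S_a\cup S_b$.
The divergence theorem and Fatou's lemma therefore give:
\begin{equation*}
B(b)-B(a)\geq\int_{\{a<u<b,\ w>0\}}\dv Y=\int_a^b\dd s\int_{S_s}\frac{\dv Y}{w}\, ,
\end{equation*}
where the coarea formula applies because $\dv Y$ is bounded below. On each
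regular level set we now use \eqref{eq:divY}, the Gauss-Bonnet theorem and the
inequality $B^2\leq W\int_{S_s}\Theta^2$. This proves \eqref{eq:B}.
\end{proof}

\begin{lemma}
\label{lemma:ode}
Suppose that $R_h\geq0$ on $D$ and that $\chi(S_s)\leq-2$ for all regular
$s\in(0,1)$. Let $0<\varepsilon\leq1/16$. If $B(0)\geq0$, $W(0)\leq\varepsilon$
and $I(1)\leq\varepsilon$, then:
\begin{equation*}
W(1)\geq\frac{\pi}{432\sqrt\varepsilon}\, .
\end{equation*}
\end{lemma}

\begin{proof}
By \eqref{eq:B}, $B$ is increasing on regular values and $B(s)\geq4\pi s$. By
\eqref{eq:I} we have $0<I\leq\varepsilon$. By \eqref{eq:W}, $W$ extends to a
positive absolutely continuous function on $[0,1]$. Choose a regular value
$s_0\in[\sqrt\varepsilon,2\sqrt\varepsilon]$, so that $\varepsilon\leq s_0^2$ and
$s_0\leq1/2$. Then:
\begin{equation}
\label{eq:Ws0}
W(s_0)\leq\varepsilon+s_0B(s_0)+\tfrac43\varepsilon s_0\leq2s_0B(s_0)\, .
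\end{equation}
For $s\geq s_0$ we have $\frac43I\leq\frac43s_0^2\leq\frac18B$. Hence
$B\leq W'\leq\frac98B$ almost everywhere on $[s_0,1]$. Define:
\begin{equation*}
\beta(s)\eqdef B(s_0)+\int_{s_0}^s\frac{3B^2}{4W}\, .
\end{equation*}
By \eqref{eq:B} we have $\beta\leq B$, so $\beta'\geq\frac23\beta W'/W$. Thus
$\beta^3/W^2$ is non-decreasing on $[s_0,1]$. By \eqref{eq:Ws0}, its value at
$s_0$ is at least $B(s_0)/(4s_0^2)\geq\pi/s_0$. Therefore:
\begin{equation*}
3\,(W^{1/3})'=\frac{W'}{W^{2/3}}\geq\frac{\beta}{W^{2/3}}
\geq\Big(\frac{\pi}{s_0}\Big)^{1/3}\, .
\end{equation*}
Integrating over $[1/2,1]$ gives
$W(1)\geq\pi/(216s_0)\geq\pi/(432\sqrt\varepsilon)$.
\end{proof}

\subsection{Exhaustion by spheres and tori}

\begin{thm}
\label{thm:exhaustion}
Let $(\Sigma,h)$ be a complete non-compact three-manifold such that
$H_2(\Sigma,\Z)=0$ and $R_h\geq0$ outside a compact set. Then every compact
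subset of $\Sigma$ lies in a domain whose boundary is a sphere or a torus. In
particular, $b_1(\Sigma)\leq1$.
\end{thm}

\begin{proof}
Since $H_2(\Sigma,\Z)=0$, every closed connected oriented surface embedded in
$\Sigma$ bounds a unique domain. Every compact set lies in a domain. Indeed, it
lies in a compact connected submanifold of codimension zero, and one boundary
component of the latter must bound a domain containing it, since otherwise
$\Sigma$ would be closed.

Suppose that the first statement fails. Then there is a domain $K$, with
$R_h\geq0$ outside $K$, such that every domain containing $K$ has boundary of
genus at least two. Given a large number $L$, choose a domain $\Omega\supset K$
with $\dist(K,\partial\Omega)\geq L$. This is possible because $h$ is complete.
Smoothing the distance to $\partial\Omega$ gives a smooth function $d$ on $D$
such that:
\begin{equation*}
d|_{\partial\Omega}=0\, ,\qquad|\nabla d|\leq2\, ,\qquad
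d\geq\tfrac12\dist(\cdot,\partial\Omega)\, .
\end{equation*}
For any $\delta>0$, the function $\eta\eqdef4/(d+\delta)$ is a damping function.
Let $u$ be a damped potential for $\eta$. We check the hypotheses of Lemma
\ref{lemma:ode}.

\emph{The level sets.} Let $s\in(0,1)$ be regular and let $K'$ be the domain
bounded by a component of $S_s$. The set $\Sigma\setminus\mathrm{int}\,\Omega$ is
closed, connected, non-compact and disjoint from $\partial K'$, so it is disjoint
from $K'$. The connected set $K$ is either contained in $K'$ or disjoint from it.
In the second case $K'\subset D$, and the maximum principle gives $u\equiv s$ on
$K'$, which is impossible for a regular value. Hence every component of $S_s$ has
genus at least two, and $\chi(S_s)\leq-2$.

\emph{The outer boundary.} Let $u_0$ be the harmonic function on $D$ with the
boundary values of $u$. It does not depend on $\delta$. Since $u$ is subharmonic,
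we have $0\leq u\leq u_0$ and hence $w\leq|\nabla u_0|$ on $\partial\Omega$. Fix
$\delta$ so small that on $\partial\Omega$ we have
$\eta=4/\delta\geq\max\{\frac32|H|,|\nabla u_0|\}$. Then $B(0)\geq0$ and
$W(0)\leq I(0)\leq I(1)$.

\emph{The inner boundary.} Fix $r_0\leq1$ such that $r\eqdef\dist(\cdot,K)$ is
smooth on the collar $\{r\leq r_0\}$ of $\partial K$ in $D$. For $L\geq9$ we have
$\eta\leq8/(L-1)\leq1$ on this collar. Let $\lambda\geq1+\sup|\Delta r|$, the
supremum being taken over the collar. Then:
\begin{equation*}
u_1\eqdef\frac{e^{-\lambda r}-e^{-\lambda r_0}}{1-e^{-\lambda r_0}}
\end{equation*}
satisfies $\Delta u_1\geq|\nabla u_1|$, so it is a subsolution of
\eqref{eq:linear} there. Thus $u_1\leq u\leq1$ on the collar, and $w$ is bounded
on $\partial K$ independently of $L$, $\Omega$ and $\delta$. Since
$\eta\leq8/L$ on $\partial K$, there is a constant $C$ depending only on $K$ and
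its collar such that:
\begin{equation*}
W(1)\leq C\, ,\qquad I(1)\leq C/L\, .
\end{equation*}
For large $L$, this contradicts Lemma \ref{lemma:ode} with $\varepsilon=C/L$.

Finally, let $K$ be any domain. Since $\Sigma\setminus\mathrm{int}\,K$ is
connected and non-compact, we have $H_3(\Sigma,K)=0$ and hence $H_2(K)=0$. The
relation $\chi(\partial K)=2\chi(K)$ then shows that $b_1(K)$ is the genus of
$\partial K$. Thus $\Sigma$ is exhausted by domains with $b_1\leq1$.
\end{proof}

\begin{cor}
\label{cor:contractible}
An open handlebody of genus at least two has no complete metric with $R_h\geq0$.
A contractible three-manifold with such a metric is diffeomorphic to $\R^3$.
\end{cor}

\begin{proof}
The first statement follows from $b_1\leq1$. For the second we argue as in
\cite{CLX}. By the Poincar\'e conjecture \cite{MT}, every embedded sphere in a
contractible $\Sigma$ bounds a ball. If a domain $K$ is bounded by a torus, the
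loop theorem gives a compressing disc. When the disc lies in $K$, the domain is a
solid torus. When it lies outside, $K$ is contained in a ball. If every compact
set lies in a ball, then $\Sigma\simeq\R^3$ by \cite{Brown}. Otherwise, Theorem
\ref{thm:exhaustion} shows that $\Sigma$ is an increasing union of solid tori,
none of which lies in a ball, and we may assume that each is null-homotopic in
the next. Such contractible manifolds are said to have genus one, and they admit
no complete metric of positive scalar curvature \cite{Wang}. A complete metric
with $R_h\geq0$ on a manifold with the latter property is Ricci-flat
\cite{Kazdan}. Hence $h$ is flat and $\Sigma\simeq\R^3$.
\end{proof}

\subsection{The fundamental group}

We use two classical obstructions, each combined with the result of
\cite{Kazdan} just quoted. A complete three-manifold with $R_h\geq0$ is flat if
it is closed and aspherical, or if its fundamental group contains that of a
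closed oriented surface of positive genus \cite{SY82,GL}.

\begin{thm}
\label{thm:pi1}
Let $(\Sigma,h)$ be a complete three-manifold with $R_h\geq0$ and
$\pi_2(\Sigma)=0$. Then $h$ is flat, or $\tS\simeq\rS^3$, or $\tS\simeq\R^3$ and
$\pi_1(\Sigma)$ is isomorphic to a subgroup of $\Q$.
\end{thm}

\begin{proof}
If $\tS$ is compact, it is a sphere \cite{MT}. Assume that $\tS$ is not compact
and that $h$ is not flat. By the Hurewicz theorem $\tS$ is contractible. Thus
$\pi_1(\Sigma)$ is torsion-free and $\tS\simeq\R^3$ by Corollary
\ref{cor:contractible}.

Let $\Gamma\subset\pi_1(\Sigma)$ be finitely generated. By Scott's theorem
\cite{Scott}, it is the fundamental group of a compact oriented three-manifold.
By the prime decomposition and the loop theorem \cite{Hempel}, it is a free
product of groups of three kinds: infinite cyclic groups, fundamental groups of
closed aspherical three-manifolds, and fundamental groups of compact
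three-manifolds with an incompressible boundary component of positive genus. A
factor of the third kind contains a surface group. A factor $\Gamma'$ of the
second kind has $H_3(\tS/\Gamma')\neq0$, so $\tS/\Gamma'$ is closed and
aspherical. Either would make $h$ flat, so $\Gamma$ is free.

The complete manifold $\tS/\Gamma$ therefore has the homotopy type of a graph. It
is non-compact and has $H_2=0$, so Theorem \ref{thm:exhaustion} shows that
$\Gamma$ has rank at most one. Thus $\pi_1(\Sigma)$ is torsion-free and locally
cyclic, hence it embeds in $\Q$.
\end{proof}


\section{The topology of regular space-times}
\label{sec:topology}

In this section we use null completeness to treat the case $\pi_2(\Sigma)\neq0$.
The lift $\tS$ of a Cauchy hypersurface is a Cauchy hypersurface of $\tM$, and
$H_2(\tS,\Z)=\pi_2(\Sigma)$. Call a closed connected oriented surface embedded in
$\tS$ \emph{essential} if its homology class is non-zero. Such a surface exists
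when $\pi_2(\Sigma)\neq0$. Since $\tS$ is simply connected, it divides $\tS$ into
two sides, and neither side has compact closure. Maximality of $\Sigma$ is not
used in the next two subsections.

\subsection{The stationary case}

\begin{prop}
\label{prop:stationary}
Let $(M,g)$ be a stationary and null geodesically complete space-time with a
smooth spacelike Cauchy hypersurface $\Sigma$. Suppose that
$\Ric(\ell,\ell)\geq0$ for all null $\ell$ and that $\pi_2(\Sigma)\neq0$. Then
there is a diffeomorphism $\tS\simeq\R\times\rS^2$ for which
$\ell=\partial_t+\partial_r$ is null and $\Ric(\ell,\ell)=0$ along $\tS$. Here
$\partial_t$ is the Killing field and $r$ is the coordinate on the factor $\R$.
\end{prop}

\begin{proof}
The Killing flow, taken future-directed, identifies $\tM$ with $\R\times\tS$. For
non-zero $v\in T\tS$, let $\Phi(v)$ be the positive number such that
$\Phi(v)\partial_t+v$ is null. This is the Fermat metric. It is a Finsler metric,
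and it is forward and backward complete because $\tS$ is a Cauchy hypersurface.
Its distance determines chronology: $(t,p)\ll(t',p')$ if and only if
$\dist_\Phi(p,p')<t'-t$. For these facts see \cite{CJS}.

Take two sequences of points which diverge on opposite sides of an essential
surface, and join them by minimizing $\Phi$-geodesics. These all cross the
surface, so a subsequence converges to a minimizing unit speed geodesic
$c\colon\R\to\tS$. Then $t\mapsto(t,c(t))$ is an inextendible achronal null
geodesic. The null splitting theorem \cite{Galloway} states that, in a null
complete space-time obeying the null energy condition, such a geodesic lies in a
smooth achronal totally geodesic null hypersurface $\cH$ which is closed as a
subset. We take $\cH$ connected.

Since $\cH$ is achronal and transverse to $\partial_t$, it is the graph of a
smooth function $r$ on an open subset of $\tS$, and
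$r(p')-r(p)\leq\dist_\Phi(p,p')$. Thus $r$ stays bounded on relatively compact
sets. Since $\cH$ is closed, the set on which $r$ is defined is closed, hence
equal to $\tS$. Write the generators of $\cH$ as $\ell=\partial_t+Y$, with $Y$ a
vector field on $\tS$. Then $\Phi(Y)=1$, so $Y$ is complete, and $\dd r(Y)=1$.
The flow of $Y$ identifies $\tS$ with $\R\times r^{-1}(0)$ and $Y$ with
$\partial_r$. The surface $r^{-1}(0)$ is connected and simply connected with
$H_2\neq0$, so it is a sphere. The Raychaudhuri equation gives
$\Ric(\ell,\ell)=0$ on $\cH$, and hence everywhere by time translation.
\end{proof}

\subsection{The generic case}

For a surface $S\subset\tS$ with unit normal $\nu$, let
$\theta\eqdef\dv_S\nu+\mathrm{tr}_Sk$ be the expansion of $e_0+\nu$. The
following is a form of the argument of Penrose \cite{Penrose}, compare
\cite{Gannon,EGP}.

\begin{lemma}
\label{lemma:penrose}
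Let $(M,g,\Sigma)$ be generic and obey the dominant energy condition. If $\tS$
contains an essential surface $S$ with $\theta\leq0$ everywhere or with
$\theta\geq0$ everywhere, then $(M,g)$ is null geodesically incomplete.
\end{lemma}

\begin{proof}
Reversing both $e_0$ and $\nu$ if necessary, assume $\theta\leq0$. Suppose that
the geodesics issuing from $S$ in the direction $e_0+\nu$ are future complete. If
one of them had no focal point, the Raychaudhuri equation would force its
expansion and shear to vanish identically. The Riccati equation would then force
its tidal operator to vanish, which is excluded. Hence each has a focal point,
and by compactness these occur at bounded affine parameter.

Let $U$ be the closed side of $S$ out of which $\nu$ points and let $E$ be the
boundary of its causal future in $\tM$. The set $E\setminus\mathrm{int}\,U$ is
closed and is covered by the geodesics above, each taken up to its first focal
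point. Hence it is compact. Project the achronal topological hypersurface $E$ to
$\tS$ along a timelike vector field. The projection is injective, hence open, and
its image is the union of $U$ with a compact set, hence closed. It is therefore
onto, so the other side of $S$ has compact closure. This is a contradiction.
\end{proof}

We use the following existence theorem of Andersson, Metzger and Eichmair
\cite{AM,Eichmair,AEM}. Let $(\Omega,h,k)$ be compact connected three-dimensional
initial data whose boundary is the disjoint union of non-empty closed surfaces
$\partial_\pm\Omega$. Suppose that $\theta>0$ on $\partial_+\Omega$ for the
outward normal and that $\theta<0$ on $\partial_-\Omega$ for the inward normal.
Then $\Omega$ contains a closed embedded oriented surface with $\theta=0$ which
is stable and homologous to $\partial_-\Omega$. By \cite{GS}, stability implies
that each component $S$ carries a smooth function $\psi>0$ with:
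\begin{equation}
\label{eq:stability}
\Delta_S\psi\leq\big(\kappa-(\mu-|J|)\big)\psi\, ,
\end{equation}
where $\mu$ and $J$ are computed from $(h,k)$ by the constraint equations.

\begin{thm}
\label{thm:generic}
Let $(M,g)$ obey the dominant energy condition and let $\Sigma$ be a complete
smooth spacelike Cauchy hypersurface such that $(M,g,\Sigma)$ is generic. If
$\pi_2(M)\neq0$, then $(M,g)$ is null geodesically incomplete.
\end{thm}

\begin{proof}
Let $S_0\subset\tS$ be an essential surface, with closed sides $\Sigma_\pm$. Put
$q\eqdef\mu-|J|>0$ and let $q_0>0$ be the minimum of $q$ on the closed
$1$-neighborhood of $S_0$. Fix $L\geq2$ with $L>16/(3q_0)$. By completeness,
there is a compact connected submanifold $\Omega$ of codimension zero whose
interior contains the closed $L$-neighborhood of $S_0$. The surfaces
$\partial_\pm\Omega\eqdef\partial\Omega\cap\Sigma_\pm$ are non-empty and
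homologous to $S_0$. Define:
\begin{equation*}
C_\pm\eqdef\{p\in\Sigma_\pm\mid\dist(p,S_0)\geq L\}\, .
\end{equation*}
Choose a smooth function $f$ supported in $C_+\cup C_-$, with $\pm f\geq0$ on
$C_\pm$. Replacing $k$ by $k+\frac12fh$ replaces $\theta$ by $\theta+f$. If $|f|$
is large enough on $\partial\Omega$, the existence theorem applies to the
modified data. One component $S$ of the resulting surface is essential, and its
expansion for the original data is $\theta=-f$. By Lemma \ref{lemma:penrose}, it
suffices to show that $S$ does not meet both $C_+$ and $C_-$.

Suppose that it does. Let $\psi$ satisfy \eqref{eq:stability} for the modified
data, and let $c$ be a shortest curve from $S\cap C_-$ to $S\cap C_+$ in the
metric $\psi^2h|_S$. The interior of $c$ avoids $C_\pm$, so the data are
unmodified along it. There the Gauss curvature of $\psi^2h|_S$ satisfies:
\begin{equation*}
\psi^{-2}(\kappa-\Delta_S\log\psi)\geq\psi^{-2}\big(q+|\nabla\log\psi|^2\big)\, .
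\end{equation*}
Parameterize $c$ by $h$-arclength $s$ with $c(0)\in S_0$. Its interval of
definition contains $[-L,L]$. Let $v\eqdef(\log\psi\circ c)'$. The index form of
$c$ is non-negative. Evaluating it on $\psi^{1/2}\zeta$ times the unit normal,
where $\zeta$ vanishes at the endpoints, gives:
\begin{equation*}
\int q\,\zeta^2\,\dd s\leq\int\Big(\zeta'^2+v\zeta\zeta'-\frac34v^2\zeta^2\Big)\dd s
\leq\frac43\int\zeta'^2\,\dd s\, .
\end{equation*}
This computation goes back to \cite{SY83}. Taking $\zeta=\max\{1-|s|/L,0\}$
yields $q_0/2\leq8/(3L)$, which contradicts the choice of $L$.
\end{proof}

\subsection{The classification}

\begin{thm}
\label{thm:topology}
Let $(M,g,\Sigma)$ be a regular space-time which is stationary or generic. Then
one of the following holds:
\begin{enumerate}[(a)]
\item $\tS\simeq\R^3$ and $\pi_1(M)$ is isomorphic to a subgroup of $\Q$.
\item $\tS\simeq\rS^3$.
\item $\Sigma$ is flat and totally geodesic, and $\mu=0$.
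\item $\tS\simeq\R\times\rS^2$ as in Proposition \ref{prop:stationary}.
\end{enumerate}
Only (a) and (b) can occur for generic space-times.
\end{thm}

\begin{proof}
If $\pi_2(\Sigma)\neq0$, the space-time is not generic by Theorem
\ref{thm:generic}, so it is stationary and Proposition \ref{prop:stationary}
gives (d). If $\pi_2(\Sigma)=0$, Theorem \ref{thm:pi1} applies by
\eqref{eq:constraint}. In the flat case, \eqref{eq:constraint} gives $k=0$ and
$\mu=0$.
\end{proof}


\section{The monodromy of non-singular U-folds}
\label{sec:monodromy}

We now return to Siegel bundles. A U-fold is called regular or generic if its
underlying space-time is.

\subsection{The obstruction}

\begin{thm}
\label{thm:monodromy}
In any theory, consider a regular U-fold which is stationary or generic. Then its
monodromy group $\Gamma$ is finite or infinite cyclic. If $\Gamma$ is infinite,
then $M$ has the homotopy type of a circle, the twisted Chern class of $P$
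vanishes, and $P$ is determined up to isomorphism by its monodromy around this
circle.
\end{thm}

\begin{proof}
We go through the cases of Theorem \ref{thm:topology}. In case (b), $\pi_1(M)$ is
finite. By \eqref{eq:vanishing}, $\varphi$ is constant on $\tS$ in case (c) and
constant along the factor $\R$ in case (d). In both cases $\varphi(\tS)$ is
compact, so $\cN(\varphi(\tS))$ is a compact $\Gamma$-invariant subset of the
Siegel upper half space. Since $\Sp(2n,\R)$ acts properly on this space and
$\Gamma$ is discrete, $\Gamma$ is finite.

In case (a), $\Gamma$ is a locally cyclic group of automorphisms of a lattice.
Abelian subgroups of $\mathrm{GL}(2n,\Z)$ are finitely generated by a theorem of
Mal'cev \cite[Chapter 2]{Segal}, so $\Gamma$ is cyclic. If it is infinite, then
$\rho$ is injective, since every proper quotient of a subgroup of $\Q$ is a
torsion group. Thus $M$ is aspherical with fundamental group $\Z$, and
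$H^2(M,Z)=0$. The last statement follows because Siegel bundles are classified by
their Siegel system and twisted Chern class \cite{LS}.
\end{proof}

\noindent By Remark \ref{rem:static}, no condition on the slicing is needed for
static solutions.

\begin{cor}
\label{cor:static}
Consider a U-fold with $M=\R\times\Sigma$, $g=-N^2\dd t^2+h$ and $(N,h,\varphi)$
independent of $t$. If $(M,g)$ is globally hyperbolic and geodesically complete,
then the monodromy group is finite or infinite cyclic.
\end{cor}

\begin{remark}
Theorem \ref{thm:topology} also restricts the DSZ charges: the class
$[\cV_\cA]\in H^2_\cD(M,\cS)$ can be non-zero only in case (d). In case (a), this
cohomology space is dual to the second homology of a union of cyclic subgroups of
$\Q$, which vanishes for all coefficients. In case (b) it vanishes by transfer.
In case (c), $\cV_\cA$ vanishes along $\Sigma$ by \eqref{eq:vanishing}.
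\end{remark}

\subsection{Static U-folds with infinite monodromy}

Let $M\eqdef\R\times(\R/\frac12\Z)\times\R^2$, with coordinates $t,z$ on the
first two factors and polar coordinates $(r,\vartheta)$ on the third. Set
$\Lambda\eqdef1+r^2$ and:
\begin{equation}
\label{eq:metric}
g=-\Lambda\,\dd t^2+\Lambda^{1/2}(\dd z^2+\dd r^2)+\frac{r^2}{\Lambda}\,\dd\vartheta^2\, .
\end{equation}
Take $V=0$ and let the scalar manifold be the hyperbolic plane:
\begin{equation}
\label{eq:target}
X=\{(x,y)\in\R^2\mid y>0\}\, ,\qquad\cG=\frac{\dd x^2+\dd y^2}{8y^2}\, .
\end{equation}
The solutions below are twisted analogues of the dilatonic Melvin universes of
\cite{GM}. For $m\in\Z$, let
$T_m\eqdef\left(\begin{smallmatrix}1&0\\-m&1\end{smallmatrix}\right)\in\Sp(2,\Z)$.

\begin{thm}
\label{thm:existence}
The metric \eqref{eq:metric} is smooth, static, globally hyperbolic and
geodesically complete. Moreover:
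\begin{enumerate}[(a)]
\item For every $m\in\Z$, it underlies a static U-fold of the rank one theory
with scalar manifold \eqref{eq:target} and $\cN=mx+\ii/y$, with monodromy
generated by $T_m$.
\item For every $n$, $\frt$ and $T\in\Sp_\frt(2n,\Z)$, it underlies a static
U-fold of a theory of rank $n+1$ and type $(1,t_1,\ldots,t_n)$ with scalar
manifold \eqref{eq:target}, with monodromy generated by $\mathrm{id}\oplus T$.
\end{enumerate}
\end{thm}

\begin{proof}
The restriction of $g$ to the factor $\R^2$ can be written as:
\begin{equation*}
\Lambda^{-1}(\dd r^2+r^2\dd\vartheta^2)
+\frac{\Lambda^{1/2}-\Lambda^{-1}}{r^2}\,(r\,\dd r)^2\, ,
\end{equation*}
which is smooth at $r=0$. The function $r$ is proper on the slices, and
$\int^\infty\Lambda^{\pm1/4}\dd r=\infty$. Hence the slice metric $h$ and the
optical metric $h/\Lambda$ are both complete, and the latter implies global
hyperbolicity. Along a geodesic, $\Lambda\dot t$ and the squared norm of the
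velocity are constant. Since $\Lambda\geq1$, both $\dot t$ and the $h$-speed are
bounded, so the geodesic is complete.

(a) Appendix \ref{app:eom} shows that the equations of motion are solved on $\tM$
by \eqref{eq:metric} and:
\begin{equation}
\label{eq:fields}
x=2z\, ,\qquad y=\Lambda\, ,\qquad F=\sqrt2\,\dd t\wedge\dd z\, .
\end{equation}
The deck transformation $z\mapsto z+\frac12$ sends $x$ to $x+1$ and $\cR$ to
$\cR+m$. This conjugates $\cJ$ by $T_m$ and multiplies the right hand side $\cV$
of \eqref{eq:selfdual} by $T_m$. Let $P$ be the flat Siegel bundle with this
monodromy and let $\cA_0$ be its flat connection. Then $\cV$ descends to a
$\dd_\cD$-closed $\cS$-valued two-form on $M$. Since $M$ retracts to a circle, we
have $\cV=\dd_\cD\alpha$ for some $\alpha\in\Omega^1(M,\cS)$. The connection
$\cA_0+\alpha$ has adjoint curvature $\cV$.

(b) Since $\Sp(2n,\R)$ is connected, there is a smooth path
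$\gamma\colon\R\to\Sp(2n,\R)$ with $\gamma(x+1)=T\gamma(x)$. Fix a taming $\cJ_0$
of $\R^{2n}$ and let $\cN'(x)$ be the period matrix of
$\gamma(x)\cJ_0\gamma(x)^{-1}$. Consider the theory with
$\cN=\mathrm{diag}(\ii/y,\cN'(x))$. The translation $x\mapsto x+1$, paired with
$\mathrm{id}\oplus T$, belongs to its duality group. Let the scalars and the
first field strength be given by \eqref{eq:fields}, and let the other field
strengths vanish. Since \eqref{eq:lagrangian} is quadratic in the latter, the
equations reduce to those of (a) with $m=0$. The bundle and connection are
obtained as before.
\end{proof}

\noindent Together, Theorems \ref{thm:monodromy} and \ref{thm:existence} give:

\begin{cor}
Let $\Gamma$ be an infinite subgroup of $\Sp_\frt(2n,\Z)$. Then
$\mathrm{id}\oplus\Gamma$ is the monodromy group of a regular stationary U-fold
of some theory of rank $n+1$ if and only if $\Gamma$ is cyclic.
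\end{cor}

\begin{remark}
Infinite monodromy also occurs with couplings allowed by supersymmetry. Ungauged
$N=1$ supergravity without superpotential is specified on a contractible complex
manifold by a K\"ahler potential and a holomorphic period matrix. On the complex
hyperbolic plane $\{(\lambda,\tau)\mid\im\lambda>2(\im\tau)^2\}$, take
respectively:
\begin{equation*}
-\tfrac18\log\big(\im\lambda-2(\im\tau)^2\big)\, ,\qquad
\cN=\mathrm{diag}\big(\ii(-\ii\lambda)^{-1/2},\ \lambda+\tau+\ii\big)\, .
\end{equation*}
The isometry $(\lambda,\tau)\mapsto(-\bar\lambda,\bar\tau)$ has fixed set
$\{\lambda=\ii y^2,\ \tau=x\}$. This set is totally geodesic with induced metric
\eqref{eq:target}, and $\cN_{11}=\ii/y$ on it. The isometry preserves $\cI_{11}$,
whose gradient is therefore tangent to the fixed set, while $\cR_{11}$ exerts no
force because $F\wedge F=0$. Thus \eqref{eq:metric} and \eqref{eq:fields}, with
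vanishing second field strength, solve this supergravity. The monodromy is
generated by $\mathrm{id}\oplus T_1$.
\end{remark}

\begin{remark}
Cases (b), (c) and (d) of Theorem \ref{thm:topology} all occur, with arbitrary
finite monodromy. Let $(\Sigma,h)$ be an oriented isometric quotient of $\rS^3$,
$\R^3$ or $\R\times\rS^2$ and let $\rho$ have finite image. Let $X$ be the
spherical factor of $\tS$ with $\cG=\frac12\Ric_h$, or a point in the flat case,
and let $\varphi$ be the projection. Take $V=0$ and let $\cN$ be constant, equal
to a fixed point of the image of $\rho$. Then $g=-\dd t^2+h$ and $F=0$ solve the
equations of motion.
\end{remark}

\begin{remark}
Outside the static case, we have not removed the assumption of a complete maximal
slice, which enters only through \eqref{eq:constraint}. We have not treated
space-times which are neither stationary nor generic. Also, the period matrix in
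Theorem \ref{thm:existence}(b) depends on $T$, and we do not determine which
cyclic groups occur in a given theory.
\end{remark}


\appendix

\section{The equations of motion of the twisted Melvin solution}
\label{app:eom}

We verify that \eqref{eq:metric} and \eqref{eq:fields} solve the theory with
$\cN=mx+\ii/y$. It suffices to work on $r>0$. Consider more generally:
\begin{equation*}
g=-e^{2a}\dd t^2+e^{2b}\dd z^2+e^{2c}\dd\vartheta^2+e^{2(a+b+c)}\dd s^2\, ,\qquad
x=2z\, ,\qquad F=\sqrt2\,\dd t\wedge\dd z\, ,
\end{equation*}
where $a,b,c$ and $y$ depend only on $s$. The forms $F$ and $xF$ are closed. So
is $y^{-1}\ast_gF$, which is a function of $s$ times $\dd s\wedge\dd\vartheta$.
Hence the right hand side of \eqref{eq:selfdual} is closed. Since $F\wedge F=0$,
the equation for $x$ is $\dv(y^{-2}\nabla x)=0$, which holds. The off-diagonal
Einstein equations hold trivially. Multiplied by $e^{2(a+b+c)}$, the energy
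densities of $F$ and of $x$ are respectively:
\begin{equation*}
\cE\eqdef\frac{2e^{2c}}{y}\, ,\qquad\cK\eqdef\frac{e^{2a+2c}}{2y^2}\, .
\end{equation*}
The components $\Ric^t_t$, $\Ric^z_z$ and $\Ric^\vartheta_\vartheta$ equal
$-e^{-2(a+b+c)}$ times $a''$, $b''$ and $c''$. The corresponding Einstein
equations, the equation for $y$ and the equation for $\Ein^s_s$ become:
\begin{gather*}
a''=\cE\, ,\qquad b''=\cE-2\cK\, ,\qquad c''=-\cE\, ,\qquad
(\log y)''=4\cE-8\cK\, ,\\
a'b'+a'c'+b'c'=\tfrac18\big((\log y)'\big)^2+\cE-\cK\, .
\end{gather*}
Our fields correspond to $r=e^s$ and:
\begin{equation*}
a=\tfrac12\log\Lambda\, ,\qquad b=\tfrac14\log\Lambda\, ,\qquad
c=s-\tfrac12\log\Lambda\, ,\qquad y=\Lambda\, .
\end{equation*}
Setting $\xi\eqdef r^2/\Lambda$, we have:
\begin{equation*}
(\log\Lambda)'=2\xi\, ,\qquad(\log\Lambda)''=4\xi(1-\xi)\, ,\qquad
\cE=2\xi(1-\xi)\, ,\qquad\cK=\tfrac12\xi(1-\xi)\, .
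\end{equation*}
The four second order equations follow, and both sides of the last equation equal
$\frac32\xi-\xi^2$.


\end{document}
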